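\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{setup}[thm]{Set Up}
\newtheorem{revision}[thm]{Revision}
\newtheorem{convention}[thm]{Convention}
\newtheorem{bonus}[thm]{Bonus}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\M}{\mathcal M}
\newcommand{\W}{\mathcal W}
\newcommand{\Bl}{\operatorname{Bl}}

\begin{document}

\title{Resolution and projectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
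An algebraic variety in characteristic zero is resolved by blowing up one ideal, whereas the known resolutions of a complex space are only projective over relatively compact open sets. We show that this restriction cannot be removed: an explicit normal hypersurface in $\C^4$ is not the image of any complex manifold under a projective morphism. The same estimate shows that no ideal compatible with \'etale morphisms resolves all algebraic threefolds in one step. In the other direction, a normal complex space of dimension $n$ is always resolved by $n-1$ blow ups. As many suffice for the flattening theorem and for Chow's lemma, where the number is optimal in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Hironaka's resolution of an algebraic variety, \cite{H1}, is a finite sequence of blow ups, and therefore the blow up of a single ideal. The analytic theorem has a weaker form. Its sequence is only locally finite, so the resolution is known to be projective only over relatively compact open sets, \cite{AHV}, \cite{BM}, \cite[Theorem 3.45]{Kol}, \cite{W}, \cite{T2}. The same restriction appears in the analytic flattening theorem and in Chow's lemma, \cite{H2}. A composite of projective analytic morphisms need not be projective, cf.\ \cite{Fu}, so one does not expect the particular resolutions in these sources to be globally projective. This leaves the question of whether some other resolution is. There is a great deal of freedom in choosing one, since a resolution need not dominate any given model, and its exceptional divisors may be as singular as one likes.

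\begin{rmk}\label{rmk:intro}
We use projective in its weakest sense: a proper morphism is projective if some line bundle on the source is ample on every fibre. A normal space with isolated singularities has a projective resolution, by Theorem \ref{three} and its proof. So does every reduced surface, because normalisation is finite. The question therefore begins with threefolds that are singular along a non-compact curve.
\end{rmk}

There the answer is negative, even if the source is allowed to have larger dimension.

\begin{thm}\label{main}
Let $q\not\equiv 0$ be an entire function with zeros of arbitrarily large order, and put
\begin{equation}\label{eq:X}
X_q=\{x^3+y^3+q(t)z^3=xyz\}\subset\C^4 .
\end{equation}
Then $X_q$ is a normal Stein threefold, and no complex manifold admits a surjective projective morphism to $X_q$. In particular, $X_q$ has no projective resolution and no projective alteration by a manifold, and no non-zero coherent ideal on $X_q$ has a smooth blow up.
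\end{thm}

The same holds for $X_q\times\C^j$, as one sees by restricting to a general slice and using Sard's theorem. So there are examples in every dimension at least three.

The threefold \eqref{eq:X} is a family of cones over plane cubics. The proof shows that, in any smooth model, a curve lying over the general cubic must break into a number of pieces at least proportional to $k$ at a zero of $q$ of order $k$, Proposition \ref{prop:key}. The degree of a relatively ample line bundle bounds the number of pieces independently of the zero.

This estimate also bears on algebraic varieties. Resolution can be performed by a \emph{sequence} of blow ups that commutes with smooth morphisms, \cite{BM}, \cite{Kol}, \cite{T2}, and one would like a \emph{single} natural blow up that does the same. Yasuda proposed higher Nash blow ups for this purpose, \cite{Y}, and Toh-Yama showed that they fail, \cite{TY}. No other natural ideal can succeed.

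\begin{thm}\label{two}
It is impossible to assign to every complex algebraic threefold $X$ a non-zero ideal $I_X$ such that $\Bl_{I_X}X$ is smooth and $f^*I_X=I_{X'}$ for every \'etale morphism $f:X'\to X$.

More generally, it is impossible to assign to every $X$ a surjective projective morphism $R(X)\to X$ from a smooth scheme, together with a relatively ample line bundle, so that both commute with \'etale base change.
\end{thm}

Although one blow up is not enough, the infinite sequences in the analytic theorems are never needed if the centres may be arbitrary coherent ideals.

\begin{thm}\label{three}
Let $X$ be a reduced complex space of dimension $n\geq1$. Put $N=n-1$ if $X$ is normal and $N=n$ otherwise. Each of the following can be achieved by a sequence $X_N\to\dots\to X_0=X$ of $N$ blow ups in nowhere dense coherent ideals.
\begin{enumerate}
\item[(a)] $X_N$ is smooth, and is isomorphic to $X$ over the smooth locus.
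\item[(b)] $X_N\to X$ factors through a given modification $X'\to X$.
\item[(c)] Given a proper morphism $Z\to X$ and a coherent sheaf on $Z$, its strict transform is flat over $X_N$.
\end{enumerate}
\end{thm}

Thus two blow ups resolve every normal threefold, and by Theorem \ref{main} this is optimal. The induction on the image of the bad locus used to prove Theorem \ref{three} is adapted from Temkin's argument for Noetherian schemes, \cite{T1}, and that of Raynaud and Gruson, \cite{RG}. What has to be added is a way of extending a local centre along a non-compact analytic set, Lemma \ref{lem:global}. For (b) and (c) the count is exact.

\begin{thm}\label{four}
For every $n\geq2$ there is a modification $X'\to\C^n$ which is not dominated by any composite of fewer than $n-1$ projective modifications of $\C^n$. Consequently $\OO_{X'}$ cannot be flattened over $\C^n$ by fewer than $n-1$ blow ups.
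\end{thm}

We do not determine the optimal number in (a) for normal spaces of dimension $n\geq4$. It lies between $2$ and $n-1$. Conventions, and the forms of Hironaka's theorems that we use, are in the appendix.

\section{Maps to a degenerating elliptic curve}\label{S:ell}

We begin with Kodaira's description of a fibre of type $I_k$, \cite{Kod}, \cite[Chapter V]{BHPV}.

\begin{revision}\label{rev:kod}
Let $\Delta$ be a disc of radius at most $1$, with coordinate $t$. There is a smooth surface $\W\to\Delta$ which equals $\C^*\times\Delta^*$ over the punctured disc, and whose central fibre is a chain of smooth rational curves $\Theta_j$, $j\in\mathbb Z$, with $\Theta_j^2=-2$. If $w$ is the coordinate on $\C^*$, then
\begin{equation}\label{eq:div}
\operatorname{div}(t)=\sum_j\Theta_j,\qquad \operatorname{div}(w)=\sum_j j\,\Theta_j .
\end{equation}
For $k\geq1$, the map $w\mapsto t^kw$ generates a free and properly discontinuous action of $\mathbb Z$ on $\W$. The quotient $\M_k\to\Delta$ is an elliptic fibration whose central fibre is a cycle of $k$ rational curves. Near a fibre of type $I_k$, every relatively minimal elliptic surface with a section is isomorphic to $\M_k$, for a suitable coordinate $t$.
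\end{revision}

The smoothness of the source will be used only through the next lemma.

\begin{lem}\label{lem:lift}
Let $Y$ be a complex manifold and $\tau:Y\to\Delta$ a holomorphic map which is nowhere locally constant. Let $\M\to\Delta$ be an elliptic surface with a section, and $\rho:Y\dashrightarrow\M$ a meromorphic map over $\Delta$.
\begin{enumerate}
\item[(1)] The map $\rho$ is holomorphic over the locus where $\M\to\Delta$ is smooth.
\item[(2)] Suppose $\M=\M_k$ and $\tau(y)=0$. Then on some neighbourhood $U$ of $y$ there are holomorphic functions $f_1,\dots,f_s$, each dividing $\tau$, a unit $e$, and integers $c_i$, such that
\begin{equation}\label{eq:wU}
w_U=e\prod_i f_i^{c_i}
\end{equation}
defines a lift $(w_U,\tau):U\setminus\tau^{-1}(0)\to\C^*\times\Delta^*$ of $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
The indeterminacy set $A$ of $\rho$ has codimension at least two. So if $U$ is a small ball, $U\setminus A$ is simply connected.

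Over a small disc $\Delta'$ where $\M$ is smooth, the universal cover of $\M$ is $\C\times\Delta'$. The restriction of $\rho$ to $U\setminus A$ lifts to this cover, and the lift extends to $U$ by Hartogs' theorem. This proves (1).

For (2), lift $\rho|_{U\setminus A}$ to $\W$, and let $w_U$ be the pull back of $w$. It is meromorphic on $U\setminus A$, hence on $U$ by Levi's theorem. By \eqref{eq:div} its zeros and poles lie in $\tau^{-1}(0)$. The ring $\OO_{Y,y}$ is factorial, so after shrinking $U$ we have \eqref{eq:wU}, with the $f_i$ the prime factors of $\tau$.
\end{proof}

We apply this in the following situation.

\begin{setup}\label{set:S}
Let $Y$, $\tau$ and $\rho:Y\dashrightarrow\M_k$ be as in Lemma \ref{lem:lift}. Let $S$ be a connected smooth surface with holomorphic maps
\[
g:S\to Y,\qquad h:S\to\M_k ,
\]
such that $\tau g=t\circ h$, and $h=\rho g$ over $\Delta^*$. Suppose that $h$ is proper and surjective, of degree $d$. Write $S_0$ for the fibre of $S$ over $0\in\Delta$.
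\end{setup}

If $Y$ were allowed to be singular, $g$ could contract all the components of $S_0$ but one. The next result says that a manifold does not permit this.

\begin{prop}\label{prop:key}
In Set Up \ref{set:S}, let $a\geq1$ be an integer such that at most $a$ irreducible components of $S_0$ are not contracted by $g$. Then
\begin{equation}\label{eq:key}
k\leq a(d+2).
\end{equation}
\end{prop}

\begin{proof}
We may suppose $k>3a$. Mark a component of the central fibre of $\M_k$ if it meets $h(C)$ for some component $C$ of $S_0$ that $g$ does not contract. If there is no such $C$, mark one component arbitrarily. Since $h(C)$ is a point or a component, each $C$ marks at most three consecutive components. So at least $k-3a$ components are unmarked, and they form at most $a$ chains. It is therefore enough to prove the following.

\begin{claim}\label{claim:chain}
A chain $Z$ of $r\geq1$ unmarked components satisfies $r\leq d-1$.
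\end{claim}

\begin{proof}[Proof of Claim \ref{claim:chain}]
As $r<k$, the chain $Z$ and a neighbourhood of it lift isomorphically to $\W$. After multiplying $w$ by a power of $t$ and renumbering, we may write $Z=\Theta_1\cup\dots\cup\Theta_r$.

The compact set $h^{-1}(Z)$ meets only components of $S_0$ that $g$ contracts. So $g$ sends any one of its connected components, say $K$, to a point $y$. Choose $U\ni y$ as in Lemma \ref{lem:lift}(2). Since $h$ is proper, $Z$ has a connected neighbourhood $N$, which we regard as a subset of $\W$, such that the connected component $V$ of $h^{-1}(N)$ containing $K$ satisfies $g(V)\subset U$. The map $h:V\to N$ is proper and generically finite. Hence it is surjective, of some degree $\delta$ with $1\leq\delta\leq d$.

A holomorphic function on $V$ has a norm on $N$. This is the product of its values on a general fibre of $h$, extended by Riemann's theorem. Let $F_i$ be the norm of $g^*f_i$. Since $g^*f_i$ divides $t$, the function $F_i$ divides $t^\delta$. So it vanishes only on the central fibre, and its order $n_{ij}$ along $\Theta_j$ satisfies
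\begin{equation}\label{eq:range}
0\leq n_{ij}\leq\delta,\qquad 0\leq j\leq r+1 .
\end{equation}
For $j=0$ and $j=r+1$ we mean the order along the branch that meets $Z$. A principal divisor has degree zero on each of the compact curves $\Theta_1,\dots,\Theta_r$, which gives
\[
n_{i,j-1}-2n_{ij}+n_{i,j+1}=0,\qquad 1\leq j\leq r .
\]
Thus $n_{i0},\dots,n_{i,r+1}$ is an arithmetic progression. Let $\sigma_i\in\mathbb Z$ be its common difference.

On the connected set $V\setminus S_0$, the functions $g^*w_U$ and $h^*w$ define two lifts of $h$ to $\C^*\times\Delta^*$. Hence $g^*w_U=t^{kb}h^*w$ for some integer $b$. Taking norms in \eqref{eq:wU} gives
\[
t^{kb\delta}\,w^\delta=(\text{unit})\cdot\prod_iF_i^{c_i}.
\]
Comparing orders along $\Theta_j$ by \eqref{eq:div}, we find $\delta(kb+j)=\sum_ic_in_{ij}$. Therefore $\delta=\sum_ic_i\sigma_i$, and some $\sigma_i$ is non-zero. For this $i$, \eqref{eq:range} yields
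\[
r+1\leq|n_{i,r+1}-n_{i0}|\leq\delta\leq d. \qedhere
\]
\end{proof}

It follows that $k-3a\leq a(d-1)$, which is \eqref{eq:key}.
\end{proof}

\section{The degenerating cone}\label{S:cone}

\begin{setup}\label{set:cone}
Let $q$ be a non-constant entire function. Let $X_q$ be given by \eqref{eq:X}, and let $\mathcal E_q\subset\PP^2\times\C$ be the family of cubics with the same equation. Put
\[
\ell=\{x=y=z=0\}\subset X_q,\qquad B=\{t\in\C\mid q(t)\neq0,\tfrac1{27}\}.
\]
We identify $\ell$ with the $t$-line, and a subscript $B$ denotes restriction over $B$.

The cubic is smooth exactly for $t\in B$. It has one node if $q(t)=0$, and is a triangle if $q(t)=\frac1{27}$. So the hypersurface $X_q$ is singular only in dimension one. Being connected, it is normal and irreducible.

Let $\M\to\C$ be the minimal resolution of $\mathcal E_q$. It has the section $(1:-1:0)$. At a zero of $q$ of order $k$, the equation of $\mathcal E_q$ near the node is $x^3+y^3-xy=-q(t)$, which is $uv=t^k$ in suitable local coordinates. Hence the fibre of $\M$ there has type $I_k$.

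Finally, let $\pi:Y\to X_q$ be a proper surjective morphism from a connected manifold, and $H$ a line bundle on $Y$ which is ample on every fibre of $\pi$. Projection from $\ell$ gives a meromorphic map $\rho:Y\dashrightarrow\M$ over $\C$. By Lemma \ref{lem:lift}(1) it is holomorphic on $Y_B$.
\end{setup}

To use Proposition \ref{prop:key} at all the zeros of $q$ at once, we need one surface defined over the whole line.

\begin{defn}\label{def:test}
A \emph{test surface} is a connected smooth surface $S$ with holomorphic maps $g:S\to\pi^{-1}(\ell)$ and $h:S\to\M$ over $\C$, such that $h$ is proper and surjective, and $h=\rho g$ over $B$. We write $d(S)$ for the degree of $h$, and $a(S)$ for the degree of $g^*H$ on a fibre of $S\to\C$.
\end{defn}

The number $a(S)$ does not depend on the fibre, because $S\to\C$ is proper and flat. It is positive, because $g$ is not constant on a fibre over $B$.

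\begin{lem}\label{lem:test}
Test surfaces exist. If $q$ is a polynomial and $\pi$, $H$ are algebraic, there is an algebraic one.
\end{lem}

\begin{proof}
Let $\Gamma\subset Y\times_\C\M$ be the graph of $\rho$, so that $\Gamma_B=Y_B$. Let $W_0$ be the part of $\Gamma$ lying over $\ell$. It is proper over $\C$.

Since $\pi$ is proper and surjective, the image of $\Gamma$ in $X_q\times_\C\M$ is closed, and over $B$ it contains the graph of the projection from $\ell$. Moving along a ray of the cone to its vertex, we see that this image contains $\ell\times_\C\M_B$. So $W_0\to\M$ is surjective. The images of the irreducible components of $W_0$ form a locally finite family of closed analytic sets, so one component $W$ maps onto $\M$.

Suppose $\dim W>2$. Over $B$ the bundle $H$ is relatively ample on $W$. So for $m\gg0$ the direct image of $H^m|_W$ on $\C$ is a non-zero coherent sheaf. By Cartan's Theorem A, $H^m|_W$ has a non-zero section. Each fibre of $W_B\to\M_B$ is compact and of positive dimension, and $H$ is ample on it, so the section vanishes somewhere on that fibre. Hence some irreducible component of the zero set still maps onto $\M$, and we replace $W$ by this component.

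After finitely many steps $\dim W=2$, and a resolution of $W$ is a test surface. In the algebraic case the same proof applies, with the affineness of the line in place of Theorem A.
\end{proof}

\begin{fact}\label{fact:bound}
If $S$ is a test surface and $q$ has a zero of order $k$, then
\[
k\leq a(S)\,(d(S)+2).
\]
\end{fact}

\begin{proof}
Take a small disc about the zero, over which $\M\cong\M_k$ by Revision \ref{rev:kod}. Let $S'$ be a connected component of the part of $S$ over this disc. It satisfies Set Up \ref{set:S}, with degree at most $d(S)$.

The map $g$ sends the central fibre of $S$ into one fibre of $\pi$. So $g^*H$ has degree at least $1$ on each component that $g$ does not contract, and degree $0$ on the others. There are therefore at most $a(S)$ components of the first kind, and Proposition \ref{prop:key} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose a manifold has a surjective projective morphism to $X_q$. Since $X_q$ is irreducible, one connected component already maps onto it, so we are in Set Up \ref{set:cone}. By Lemma \ref{lem:test} and Fact \ref{fact:bound}, the orders of the zeros of $q$ are bounded. This contradicts the hypothesis. The last assertion follows because a blow up is projective.
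\end{proof}

Functions $q$ as in Theorem \ref{main} exist by Weierstrass' theorem. For resolutions the estimate takes a simpler form.

\begin{bonus}\label{bonus}
If $\pi$ is a modification, then so is the map from $Y_B$ to the blow up of $(X_q)_B$ along $\ell$. The strict transform of the exceptional divisor gives a test surface with $d=1$. So on any projective resolution of $X_{t^k}$, every relatively ample line bundle has degree at least $k/3$ on the general cubic of this divisor.
\end{bonus}

\begin{proof}[Proof of Theorem \ref{two}]
The first assertion follows from the second, on taking $R(X)=\Bl_{I_X}X$ with its bundle $\OO(1)$. So suppose that there is an assignment $X\mapsto(R(X),H_X)$ as in the second assertion.

Write $X_{(k)}$ for the algebraic variety $X_{t^k}$. The map $t\mapsto t^k$ defines a morphism $X_{(k)}\to X_{(1)}$ which is \'etale over $t\neq0$. Hence over $t\neq0$ the pair $(R(X_{(k)}),H_{X_{(k)}})$ is the pull back of $(R(X_{(1)}),H_{X_{(1)}})$.

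Choose a connected component $Y$ of $R(X_{(1)})$ which maps onto $X_{(1)}$, and an algebraic test surface $S$ for it. Pull $S$ back along $t\mapsto t^k$ over $t\neq0$, and take a connected component $S_k^\circ$. It maps to a connected component $Y_k$ of $R(X_{(k)})$. This component contains a non-empty open set which is \'etale over $Y$, so it maps onto $X_{(k)}$.

Now complete $S_k^\circ$ to a smooth surface $S_k$ which is proper over the line, and resolve the indeterminacies of its maps to $Y_k$ and to the elliptic surface. This makes $S_k$ a test surface for $Y_k$. Computing on a general fibre gives $a(S_k)\leq a(S)$ and $d(S_k)\leq d(S)$. By Fact \ref{fact:bound}, $k\leq a(S)(d(S)+2)$ for every $k$, which is impossible.
\end{proof}

\section{Globalising the centres}\label{S:global}

The modifications supplied by Hironaka's theorems have the following property, by Revision \ref{rev:hir} and Fact \ref{fact:comp}.

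\begin{defn}\label{def:loc}
Let $A\subset Y$ be a nowhere dense closed analytic subset. A modification $\mu:Y'\to Y$ is \emph{locally a blow up along $A$} if, over every relatively compact open set $V\subset Y$, it is the blow up of a coherent ideal $J_V$ on $V$ whose zero set lies in $A$.
\end{defn}

The ideals $J_V$ need not be compatible, and Theorem \ref{main} shows that in general they cannot be made so. It is nevertheless possible to work with an ideal defined on all of $Y$, if it only has to be correct near a given compact set.

\begin{lem}\label{lem:global}
Let $\mu:Y'\to Y$ be locally a blow up along $A$, with $Y'$ smooth, and let $K\subset Y$ be compact. Then there is a coherent ideal $I$ on $Y$, with zero set in $A$, such that $\Bl_IY\cong Y'$ over a neighbourhood of $K$.
\end{lem}

\begin{proof}
Choose relatively compact open sets with $K\subset V_0$ and $\overline V_0\subset V_1$. Let $D_1,\dots,D_s$ be the irreducible components of $\mu^{-1}(A)$ which are divisors and meet the compact set $\mu^{-1}(\overline V_0)$.

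For each $j$, only finitely many irreducible components of $D_j\cap\mu^{-1}(V_1)$ meet $\mu^{-1}(\overline V_0)$. Choose a smooth point of $D_j$ on each of them, and join these points by paths in the smooth locus of $D_j$, which is connected. Let $V$ be a relatively compact open set containing $V_1$ and the images of all these paths. Then $D_j\cap\mu^{-1}(V_0)$ lies in a single irreducible component of $D_j\cap\mu^{-1}(V)$.

Let $e_j$ be the order of $J_V\OO_{Y'}$ along that component, and put $E=\sum_je_jD_j$. This is a Cartier divisor on the whole of $Y'$, and $J_V\OO_{Y'}=\OO(-E)$ over $V_0$. Define
\[
I=\ker(\OO_Y\to\mu_*\OO_E).
\]
It is coherent by Grauert's theorem, and its zero set lies in $A$.

We now work over $V_0$. There $J_V\subset I$ and $I\OO_{Y'}\subset\OO(-E)$, so $I\OO_{Y'}=\OO(-E)$. This gives a morphism $Y'\to Y''=\Bl_IY$. It is proper with dense image, hence surjective. On $Y''$ we can write $J_V\OO_{Y''}=\mathfrak a\cdot I\OO_{Y''}$ for some ideal $\mathfrak a$. The pull back of $\mathfrak a$ to $Y'$ is the unit ideal, so $\mathfrak a$ is the unit ideal. Thus $J_V$ is invertible on $Y''$, and we obtain a morphism $Y''\to Y'$. The two morphisms are inverse on dense open sets of reduced spaces, so they are inverse everywhere.
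\end{proof}

Infinitely many such ideals can be combined, provided they belong to different components of an analytic set.

\begin{lem}\label{lem:product}
Let $p:Y\to X$ be a modification, and $Z\subset X$ a nowhere dense closed analytic subset with irreducible components $Z_i$. For each $i$, let $z_i\in Z_i$ be a point on no other component. Let $I_i$ be a coherent ideal on $Y$ whose zero set, near $p^{-1}(z_i)$, lies in $p^{-1}(Z)$. Then there is a coherent ideal $I$ on $Y$, with zero set in $p^{-1}(Z)$, which equals $I_i$ near $p^{-1}(z_i)$ for every $i$.
\end{lem}

\begin{proof}
Let $\mathfrak z_i$ be the ideal of $p^{-1}(Z_i)$. By the Nullstellensatz and the compactness of $p^{-1}(z_i)$, there is an $m_i$ with $\mathfrak z_i^{m_i}\subset I_i$ near that fibre. The family $(Z_i)$ is locally finite, so
\[
I=\prod_i\,(I_i+\mathfrak z_i^{m_i})
\]
is a coherent ideal. Near $p^{-1}(z_i)$ its $i$th factor is $I_i$, and the other factors are trivial.
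\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
For (b), Revision \ref{rev:hir} allows us to assume that $X'$ is smooth and that $X'\to X$ is locally a blow up in the sense of Definition \ref{def:loc}.

We treat (a) and (b) together. Suppose that $p:X_j\to X$ has been constructed. In case (a), call a point of $X_j$ \emph{bad} if it is singular. In case (b), call it bad if the meromorphic map $X_j\dashrightarrow X'$ is not holomorphic there. The bad points form a nowhere dense closed analytic set. So does its image $Z^j\subset X$, and $\dim Z^0\leq N-1$. It suffices to prove the following.

\begin{claim}\label{claim:step}
If $Z^j$ is not empty, there is a blow up $X_{j+1}\to X_j$, with centre lying over $Z^j$, such that $\dim Z^{j+1}<\dim Z^j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:step}]
On each irreducible component of $Z^j$ choose a point $z_i$ which lies on no other component. We first find an ideal $I_i$ on $X_j$, as in Lemma \ref{lem:product}, whose blow up has no bad point over $z_i$.

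In case (a), take a resolution of $X_j$ which is locally a blow up along the singular locus. Apply Lemma \ref{lem:global} to it, with $K=p^{-1}(z_i)$, and let $I_i$ be the resulting ideal.

In case (b), apply Lemma \ref{lem:global} to $X'\to X$, with $K=\{z_i\}$. Let $J$ be the pull back to $X_j$ of the resulting ideal. Near $p^{-1}(z_i)$, the map to $X'$ is holomorphic exactly where $J$ is invertible. Put $I_i=J\cdot J^{-1}$, where $J^{-1}=\mathscr Hom(J,\OO)$ is regarded as a fractional ideal. Then $I_i$ is a coherent ideal which is trivial wherever $J$ is invertible. If a product of two fractional ideals is invertible, so is each factor. Hence $J$ becomes invertible on the blow up of $I_i$, as required.

In both cases, let $X_{j+1}$ be the blow up of the ideal given by Lemma \ref{lem:product}. Then $Z^{j+1}$ is a closed analytic subset of $Z^j$ which contains none of the $z_i$. So it has smaller dimension.
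\end{proof}

After at most $N$ steps there are no bad points. This proves (a) and (b).

For (c), let $X'\to X$ be a modification over which the strict transform $\mathscr F'$ of the sheaf is flat, Revision \ref{rev:hir}(3). By (b), choose $X_N\to X'$. The pull back of $\mathscr F'$ is flat over $X_N$, so it has no sections supported over a nowhere dense analytic subset of $X_N$. It is also a quotient of the pull back of the original sheaf, and agrees with it over a dense open set. It is therefore the strict transform.
\end{proof}

The proof shows that $1+\dim Z^0$ blow ups suffice. This justifies the assertion about isolated singularities in Remark \ref{rmk:intro}.

\section{Counting the blow ups}\label{S:count}

The example for Theorem \ref{four} is a rational curve which breaks into arbitrarily many pieces, each of which breaks again in the same way.

\begin{setup}\label{set:tree}
Put $m=n-2$, and take coordinates $(x,y,t_1,\dots,t_m)$ on $\C^n$. For a sequence $\kappa=(k_1,\dots,k_j)$ of positive integers, with $0\leq j\leq m$, let
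\[
T_\kappa=\{x=y=0,\ t_1=k_1,\dots,t_j=k_j\}\cong\C^{m-j}.
\]
We construct manifolds $X^{(j)}\to\C^n$. Each carries a locally finite family of disjoint closed submanifolds, the \emph{rulings of stage $j$}. Each ruling is isomorphic over $\C^n$ to some $T_\kappa\times\PP^1$, with $\kappa$ of length $j$.

Let $X^{(0)}$ be the blow up of $T_\emptyset$. Its exceptional divisor is the only ruling of stage $0$.

Suppose that $X^{(j)}$ has been constructed and that $j<m$. For each ruling $C\cong T_\kappa\times\PP^1$ of stage $j$, and each $k\geq1$, choose distinct points $p_1,\dots,p_k\in\PP^1$. Let $X^{(j+1)}$ be the blow up of $X^{(j)}$ along the union of all the submanifolds $T_{(\kappa,k)}\times\{p_l\}$ obtained in this way. The strict transform of $C$ is its own blow up along these submanifolds. So over $T_{(\kappa,k)}$ it has $k$ exceptional divisors, each isomorphic to $T_{(\kappa,k)}\times\PP^1$. We call them the \emph{$k$th children} of $C$. The children of all the rulings of stage $j$ are the rulings of stage $j+1$.

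Put $X'=X^{(m)}$, and from now on replace every ruling by its strict transform in $X'$. A ruling over $T_\kappa$ is irreducible of dimension $\dim T_\kappa+1$, and its children are distinct divisors in it.
\end{setup}

\begin{proof}[Proof of Theorem \ref{four}]
Let $Y_r\to\dots\to Y_0=\C^n$ be a sequence of projective modifications, with a morphism $\varphi:Y_r\to X'$ over $\C^n$. Note that $\varphi$ is proper and surjective.

A \emph{lift} of a ruling $C$ is an irreducible closed analytic set $D\subset Y_r$ with $\varphi(D)=C$ and $\dim D=\dim C$. Write $D_i$ for its image in $Y_i$. The \emph{height} of $D$ is the least $i$ such that $\dim D_i=\dim D$. Since $\dim D_0=\dim D-1$, the height lies between $1$ and $r$.

The ruling of stage $0$ is a divisor in $X'$, so it has a lift. The inequality $r\geq m+1=n-1$ therefore follows from the next claim.

\begin{claim}\label{claim:height}
If a ruling $C$ of stage $j<m$ has a lift $D$ of height $i$, then some child of $C$ has a lift of height greater than $i$.
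\end{claim}

\begin{proof}[Proof of Claim \ref{claim:height}]
Let $T=T_\kappa$ be the image of $C$, and put $e=\dim T$. Then $\dim D=e+1$ and $\dim D_{i-1}=e$. Let $H$ be the pull back to $D$ of a line bundle on $Y_i$ which is ample on the fibres of $Y_i\to Y_{i-1}$. Over a dense Zariski open set $T^\circ\subset T$, the fibres of $D\to T$ are reduced curves of constant $H$-degree $a$.

Choose a positive integer $k>a$, and put $T'=T_{(\kappa,k)}$. For each $k$th child of $C$, some irreducible component of its preimage in $D$ maps onto it. This component has dimension $e$, so it is a lift. We obtain distinct lifts $D^1,\dots,D^k\subset D$. The preimage of $T'$ in the irreducible space $D_{i-1}$ has dimension at most $e-1$. Hence each $D^l$ has height at least $i$. Suppose that all of them have height exactly $i$.

Let $o$ be a general point of $T'$. The fibre $D_o$ of $D\to T$ has dimension one, and its image in $Y_{i-1}$ is finite. So $H$ has non-negative degree on every component of $D_o$. Each $D^l$ contains a component of $D_o$ which is not contracted in $Y_i$, and on which $H$ therefore has positive degree. These $k$ components are distinct, because the pairwise intersections of the $D^l$ have dimension at most $e-1=\dim T'$.

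Now choose a small disc $\Delta\subset T$ through $o$, with $\Delta\setminus\{o\}\subset T^\circ$. The preimage $\Sigma$ of $\Delta$ in $D$ is locally cut out by $e-1$ equations, so its components have dimension at least two. Its fibres over $\Delta$ have dimension one. Hence every component of $\Sigma$ dominates $\Delta$, and $\Sigma$, with its reduced structure, is flat over $\Delta$. Its central fibre then has $H$-degree $a$. By the previous paragraph this degree is at least $k$, contradicting $k>a$.
\end{proof}

Finally, suppose that the strict transform of $\OO_{X'}$ is flat over $Y_r$. Then the strict transform of $X'$ is a flat modification of $Y_r$, hence is isomorphic to $Y_r$. So $Y_r$ dominates $X'$, and again $r\geq n-1$.
\end{proof}

\appendix
\section{Appendix}

\subsection{Generalities on complex spaces}

\begin{convention}
Complex spaces that occur as bases or as modifications are reduced, Hausdorff and finite dimensional, with countable topology. A \emph{modification} is a proper morphism which is an isomorphism between the complements of nowhere dense closed analytic sets. A \emph{blow up} is taken in a coherent ideal with nowhere dense zero set. The \emph{strict transform} of a sheaf under a modification of the base is its pull back, modulo the sections supported over nowhere dense analytic subsets of the new base.
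\end{convention}

We use the following three results.

\begin{revision}\label{rev:hir}
Let $Y$ be a reduced complex space.
\begin{enumerate}
\item[(1)] (Resolution, \cite{AHV}, \cite{BM}, \cite{W}.) There is a modification $Y'\to Y$, with $Y'$ smooth, which over every relatively compact open set is a finite sequence of blow ups with centres lying over the singular locus of $Y$.
\item[(2)] (Chow's lemma, \cite{H2}.) Every modification of $Y$ is dominated by a locally finite sequence of blow ups.
\item[(3)] (Flattening, \cite{H2}.) If $Z\to Y$ is proper and $\mathscr F$ is coherent on $Z$, there is a modification of $Y$ over which the strict transform of $\mathscr F$ is flat.
\end{enumerate}
In (2) the images of the centres form a locally finite family, so their union is a nowhere dense closed analytic set. Applying (1) after (2), and using Fact \ref{fact:comp} below, we see that every modification is dominated by a smooth one which is locally a blow up in the sense of Definition \ref{def:loc}.
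\end{revision}

\subsection{Composing blow ups}

The next fact is standard, cf.\ \cite{HR}, \cite{RG}. We recall the proof because it shows where relative compactness is used.

\begin{fact}\label{fact:comp}
Over a relatively compact open set, a finite sequence of blow ups is the blow up of one ideal, whose zero set lies in the union of the images of the centres.
\end{fact}

\begin{proof}
By induction it suffices to treat $b:Y_1=\Bl_JY\to Y$, followed by the blow up of an ideal $J_1$ on $Y_1$. We use the relative form of Serre's theorems, \cite[Chapter IV]{BS}. Over a relatively compact open set, and for $m\gg0$ depending on that set, we have $b_*(J^m\OO_{Y_1})=J^m$, and $J_1J^m\OO_{Y_1}$ is generated by its direct image $J'\subset J^m$. The composite is then the blow up of $JJ'$.
\end{proof}

\begin{thebibliography}{BHPV}

\bibitem[AHV]{AHV} J.~M. Aroca, H.~Hironaka and J.~L. Vicente, \emph{Desingularization theorems}, Mem. Mat. Inst. Jorge Juan \textbf{30}, Madrid, 1977.

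\bibitem[BS]{BS} C.~B\u anic\u a and O.~St\u an\u a\c sil\u a, \emph{Algebraic methods in the global theory of complex spaces}, Wiley, 1976.

\bibitem[BHPV]{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[BM]{BM} E.~Bierstone and P.~Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. \textbf{128} (1997), 207--302.

\bibitem[Fu]{Fu} O.~Fujino, \emph{Minimal model program for projective morphisms between complex analytic spaces}, arXiv:2201.11315.

\bibitem[H1]{H1} H.~Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

\bibitem[H2]{H2} H.~Hironaka, \emph{Flattening theorem in complex-analytic geometry}, Amer. J. Math. \textbf{97} (1975), 503--547.

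\bibitem[HR]{HR} H.~Hironaka and H.~Rossi, \emph{On the equivalence of imbeddings of exceptional complex spaces}, Math. Ann. \textbf{156} (1964), 313--333.

\bibitem[Kod]{Kod} K.~Kodaira, \emph{On compact analytic surfaces II}, Ann. of Math. \textbf{77} (1963), 563--626.

\bibitem[Kol]{Kol} J.~Koll\'ar, \emph{Lectures on resolution of singularities}, Ann. of Math. Stud. \textbf{166}, Princeton, 2007.

\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[T1]{T1} M.~Temkin, \emph{Desingularization of quasi-excellent schemes in characteristic zero}, Adv. Math. \textbf{219} (2008), 488--522.

\bibitem[T2]{T2} M.~Temkin, \emph{Functorial desingularization of quasi-excellent schemes in characteristic zero: the nonembedded case}, Duke Math. J. \textbf{161} (2012), 2207--2254.

\bibitem[TY]{TY} R.~Toh-Yama, \emph{Higher Nash blowups of the $A_3$-singularity}, Comm. Algebra \textbf{47} (2019), 4541--4564.

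\bibitem[W]{W} J.~W\l odarczyk, \emph{Resolution of singularities of analytic spaces}, Proceedings of G\"okova Geometry-Topology Conference 2008, 31--63.

\bibitem[Y]{Y} T.~Yasuda, \emph{Higher Nash blowups}, Compos. Math. \textbf{143} (2007), 1493--1510.

\end{thebibliography}

\end{document}
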